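\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{amsthm}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\BB}{{\mathbb B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{corollary}{\bf Corollary}

\begin{document}

\title[Oka structures on non-compact manifolds]{Oka structures on non-compact manifolds and acyclic embeddings of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Gromov's question on the homotopy types of Oka manifolds was recently answered by Guo, Kusakabe and Wang. We address the finer question of diffeomorphism types. We show that every complex structure on a connected non-compact manifold of complex dimension at least three can be deformed, through complex structures, to an Oka structure. As a consequence, for $d \geq 3$, every countable CW complex of dimension $d$ is homotopy equivalent to an Oka manifold of dimension $d$, and this dimension is optimal. Finally we show that every complex manifold embeds acyclically as a hypersurface in an Oka manifold.
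\end{abstract}

\maketitle

\section{Introduction}
\label{sec_introduction}

\noindent Oka theory is concerned with two classes of complex manifolds. Stein manifolds are the natural sources of holomorphic maps, and Oka manifolds are the natural targets. A complex manifold $Y$ is \emph{Oka} if holomorphic maps to $Y$ from a neighbourhood of a compact convex set in $\CC^m$ are, on that set, uniform limits of entire maps $\CC^m \to Y$. Every continuous map from a Stein manifold to $Y$ is then homotopic to a holomorphic one. The elliptic manifolds of Gromov \cite{Gromov:1989} are Oka. Our general reference for the subject is \cite{Forstneric:2017}.

The smooth manifolds underlying Stein manifolds of dimension $n \geq 3$ were determined by Eliashberg \cite{Eliashberg:1990}. They are the almost complex manifolds having a Morse exhaustion function with no critical point of index greater than $n$. For Oka manifolds, work has concentrated on Gromov's question of which homotopy types occur. Ritter \cite{Ritter:2013} obtained all graphs, using affine quotients of $\CC^3$. Guo, Kusakabe and Wang \cite{Guo:2026} have now obtained every countable CW complex of finite dimension $d$, using domains in $\CC^{d+2}$ or $\CC^{d+3}$. These constructions produce particular manifolds of the desired homotopy type. They do not tell us whether a given smooth manifold can be made Oka.

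Our main result, Theorem \ref{thm_main} in Section \ref{sec_okastructures}, is a counterpart of Eliashberg's theorem. \emph{Every complex structure on a connected non-compact manifold of complex dimension at least three is homotopic, through complex structures, to an Oka structure.} Thus for such manifolds the Oka property imposes no topological restriction beyond the existence of a complex structure. The theorem has a relative form, in which the structure is left unchanged near a given closed set.

The proof rests on a criterion of An, Du, Guo, Wang and Xie \cite{An:2026}, according to which a manifold with enough local families of entire curves is Oka. In Section \ref{sec_discs} we deduce from it that the Oka property spreads from an open set to all analytic discs with boundary in that set. We then cut the given manifold along many small pieces of real hypersurface and attach an Oka domain at each cut. The main point is to arrange the cuts so that the attached domains generate the whole manifold by repeated filling of discs, while the cuts can still be pushed off to infinity by an isotopy. We achieve this by placing them along totally real tori.

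In Section \ref{sec_newexamples} we collect the resulting examples. Every compact complex manifold of dimension at least three admits an Oka structure once a point is removed. For $d \geq 3$ we find the least dimension in which all countable $d$-dimensional homotopy types are represented by Oka manifolds: it is $d$.

The homotopy theory of L\'arusson \cite{Larusson:2004} leads to the problem of embedding a manifold \emph{acyclically}, that is, by a proper holomorphic embedding which is a homotopy equivalence, into a manifold with the Oka property. Ritter did this for open Riemann surfaces, with elliptic targets of dimension six, and asked whether the dimension can be lowered. In \cite{Guo:2026} it is done for all Stein manifolds, with Oka domains in Euclidean spaces as targets. In Section \ref{sec_acyclicembeddings} we show that every complex manifold, Stein or not, embeds acyclically into an Oka manifold with codimension one.

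\section{Analytic discs and Oka open sets}
\label{sec_discs}

\noindent
We write $\Delta$ for the open unit disc. An \emph{analytic disc} in a complex manifold $Y$ is a map $f : \overline\Delta \to Y$ that is holomorphic on a neighbourhood of $\overline\Delta$. Its \emph{centre} is $f(0)$ and its \emph{boundary} is $f(\partial\Delta)$. We often identify a disc with its image. A disconnected manifold is Oka when all its components are.

We use two results from Oka theory. The first is the Oka property with approximation \cite[Thm.\ 5.4.4]{Forstneric:2017}: a continuous map from a Stein manifold to an Oka manifold, holomorphic near a holomorphically convex compact set, can be approximated uniformly on that set by globally holomorphic maps. The second is the following criterion from \cite{An:2026}, stated as in \cite[Sec.\ 2]{Guo:2026}.

\begin{theorem}[An, Du, Guo, Wang and Xie]
\label{thm_criterion}
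Suppose that every point of a complex manifold $Y$ has a neighbourhood $V$ with finitely many holomorphic maps $h_j : V \times \CC \to Y$ such that, for all $y \in V$, we have $h_j(y,0) = y$ and the vectors $\partial_\tau h_j(y,\tau)|_{\tau=0}$ span $T_yY$. Then $Y$ is Oka.
\end{theorem}

After shrinking $V$, it is enough to check the spanning condition at the given point. We first apply the criterion to the domains that will later be attached. For a non-empty open set $c \subset \CC^{n-1}$, $n \geq 2$, let
\[
	T(c) = \{(t,w) \in \CC \times \CC^{n-1} : w \in c \ \text{ or } \ |t| > 1\}\,.
\]
These domains play a role similar to that of the Oka tubes of Forstneri\v c and Kusakabe \cite{Forstneric:2025}.

\begin{lemma}
\label{lem_model}
The domain $T(c)$ is Oka. If some diffeomorphism $\CC^{n-1} \to \RR^{2n-2}$ takes $c$ to a convex set, then $T(c) \cap \{|t| \geq 1\}$ is diffeomorphic, as a manifold with boundary, to $(\partial\Delta \times c) \times [0,\infty)$.
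\end{lemma}
\begin{proof}
Let $(t_0,w_0) \in T(c)$. There is a polynomial map $g : \CC \to \CC^{n-1}$ with $g(t_0) = w_0$ and $g(\overline\Delta) \subset c$. If $w_0 \in c$ we take $g$ constant. Otherwise $|t_0| > 1$, and we take $g(t) = w_* + (t/t_0)^m(w_0 - w_*)$ with $w_* \in c$ and $m$ large. For $(t,w)$ near $(t_0,w_0)$ and $a \in \CC^{n-1}$ small, the entire curve
\[
	\tau \mapsto (t+\tau,\ w + g(t+\tau) - g(t) + \tau a)
\]
has its second component in $c$ whenever $|t+\tau| \leq 1$, so it lies in $T(c)$. The initial velocities $(1, g'(t)+a)$ span $\CC^n$ as $a$ varies, and Theorem \ref{thm_criterion} applies.

Now let $u$ be global real coordinates on $\CC^{n-1}$ in which $c$ is a convex neighbourhood of $0$. Let $\chi \geq 0$ be a bounded smooth function of $u$ that is positive exactly on $c$, and put $s = |t|-1$. Consider the flow
\[
	\dot s = s + \chi(u)\,, \qquad \dot u = u\,,
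\]
with $\arg t$ fixed. It exists for all positive time on $T(c) \cap \{s \geq 0\}$, and it enters this set transversely along $\partial\Delta \times c$. Along a backward trajectory, $s$ stays positive as long as $u \notin c$. Since $u \to 0$ and $\chi(0) > 0$, the trajectory reaches $\partial\Delta \times c$ in finite time. The flow therefore gives the required diffeomorphism.
\end{proof}

We recall how analytic discs are perturbed. Let $f$ be an analytic disc in an $n$-dimensional manifold $Y$. Its graph has a Stein neighbourhood and $f^*TY$ is trivial. Hence there is a holomorphic map $F(\tau,u)$ to $Y$, defined near $\overline\Delta \times \{0\}$ in $\CC \times \CC^n$, such that $F(\cdot,0) = f$ and $(\tau,u) \mapsto (\tau,F(\tau,u))$ is an open embedding (see \cite[Sec.\ 2]{An:2026}). The centres of the discs $F(\cdot,u)$ fill a neighbourhood of $f(0)$. The discs
\begin{equation}
\label{eq_perturbation}
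	f_a(\tau) = F(\tau,\tau a)\,, \qquad a \in \CC^n \text{ small}\,,
\end{equation}
all have centre $f(0)$, and the vectors $f_a'(0)$ span $T_{f(0)}Y$. Call a set \emph{thin} if it is contained in a countable union of smooth submanifolds of real codimension at least three. For $\tau \neq 0$ the map $a \mapsto f_a(\tau)$ is a submersion. By transversality, $f_a$ therefore avoids a given thin set for almost all $a$, provided that $f(0)$ is not in that set.

For an open set $O \subset Y$, let $O'$ be the union of all analytic discs in $Y$ with boundary in $O$. Every point of $O'$ is the centre of such a disc, so $O'$ is an open set containing $O$. Propagation from the boundary of a disc to its centre is one of the ideas used in \cite{OpenAI:2026} and \cite{An:2026}. We prove the form that we need by the usual gluing of sprays.

\begin{lemma}
\label{lem_propagation}
If $O$ is Oka, then so is $O'$.
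\end{lemma}
\begin{proof}
Let $f$ be an analytic disc with boundary in $O$, and take $F$ as above. Let $\BB$ be the unit ball in $\CC^n$ and $A = \{1 < |\tau| < \rho\}$. Rescaling $u$ and taking $\rho$ close to $1$, we may assume that $F$ is defined near $\rho\overline\Delta \times 3\overline\BB$ and maps $\overline A \times 3\overline\BB$ into $O$. The latter set is holomorphically convex in $\CC^* \times \CC^n$, and a slightly larger product is a retract of $\CC^* \times \CC^n$. Thus $F$ can be approximated on $\overline A \times 3\overline\BB$ by a holomorphic map $G : \CC^* \times \CC^n \to O$. On $A \times 2\BB$ we then have
\[
	G(\tau,u) = F(\tau, u + e(\tau,u))\,,
\]
where $e$ is holomorphic and as small as we please.

Laurent expansion in $\tau$ splits a bounded holomorphic map $g : A \times \BB \to \CC^n$ as $g_+ + g_-$, with $g_+$ holomorphic for $|\tau| < \rho$ and $g_-$ holomorphic for $|\tau| > 1$. Both parts are bounded by a fixed multiple of $\sup |g|$. For small $e$, the Cauchy estimates and the contraction principle give a solution of
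\[
	g(\tau,u) = e(\tau, u - g_-(\tau,u))
\]
with $\sup|g| \leq \sup|e|$. The two expressions
\[
	H(\tau,u) = \begin{cases} F(\tau, u + g_+(\tau,u))\,, & |\tau| < \rho\,, \\ G(\tau, u - g_-(\tau,u))\,, & |\tau| > 1\,, \end{cases}
\]
agree on $A \times \BB$ and define a holomorphic map $H : \CC \times \BB \to Y$, close to $F$ on $\Delta \times \BB$. Since $H(\tau,u) \in O$ for $|\tau| > 1$, the image of $H$ lies in $O'$.

Inverting $H(0,\cdot)$ near $f(0)$, we obtain a family $h(y,\tau) = H(\tau, H(0,\cdot)^{-1}(y))$ of entire curves in $O'$ with $h(y,0) = y$. Its initial velocity at $y = f(0)$ is arbitrarily close to $f'(0)$. Doing this for $n$ of the discs \eqref{eq_perturbation} with independent velocities verifies the hypothesis of Theorem \ref{thm_criterion} for $O'$ at $f(0)$.
\end{proof}

Put $O_0 = O$ and $O_{j+1} = O_j'$. We call $\widehat O = \bigcup_j O_j$ the \emph{disc closure} of $O$ in $Y$. It is open, and it contains every analytic disc whose boundary it contains. The following is the result that we shall use.

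\begin{proposition}
\label{prop_closure}
Let $O$ be an Oka open subset of a complex manifold $Y$ with $\widehat O = Y$. If $E \subset Y \setminus O$ is closed and thin, then $Y \setminus E$ is Oka.
\end{proposition}
\begin{proof}
By the perturbation \eqref{eq_perturbation}, $O_{j+1} \setminus E$ is the union of the analytic discs in $Y \setminus E$ with boundary in $O_j \setminus E$. Lemma \ref{lem_propagation} shows inductively that all the sets $O_j \setminus E$ are Oka. An increasing union of Oka open sets is Oka, directly from the definition.
\end{proof}

\section{Oka structures on non-compact manifolds}
\label{sec_okastructures}

\noindent
In this section $X$ is a connected complex manifold of dimension $n \geq 3$, with complex structure $J$. We call a closed set $K \subset X$ \emph{admissible} if we can choose a closed set $L \subset X$ disjoint from $K$, together with
\begin{enumerate}[(a)]
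\item for each $x \in X$, an analytic disc with centre $x$ and boundary in the interior of $L$,
\item for each $x \in X \setminus K$, a proper path $[0,\infty) \to X$ that starts at $x$ and avoids $K$,
\end{enumerate}
in such a way that, for every compact $C \subset X$, the points whose disc or path meets $C$ form a relatively compact set.

If $X$ is non-compact, the empty set is admissible. Indeed, we take $L = X$ and constant discs. We exhaust $X$ by compact sets $\varnothing = C_0 \subset C_1 \subset \cdots$ whose complements have no relatively compact components, and join the points of $C_{j+1} \setminus C_j$ to infinity outside $C_j$.

\begin{theorem}
\label{thm_main}
Let $(X,J)$ be a connected non-compact complex manifold of dimension $n \geq 3$. There is a smooth path $J_s$, $s \in [0,1]$, of integrable complex structures on $X$ such that $J_0 = J$ and $(X,J_1)$ is Oka. If $K \subset X$ is admissible, then the $J_s$ can all be taken equal to $J$ on a neighbourhood of $K$.
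\end{theorem}

We first construct an Oka manifold by cutting $X$ and attaching copies of the domains in Lemma \ref{lem_model}. Afterwards we correct its diffeomorphism type.

Choose a family of coordinate charts in $X \setminus K$, locally finite in $X$. We require that the $i$th chart contain the closed unit polydisc $\Pi_i$ of its coordinates, and that the concentric polydiscs $\frac12\Pi_i$ cover $L$. Let $P_i = \{|z_1| = \dots = |z_n| = 1\}$ be the distinguished boundary of $\Pi_i$. Starting from a cover by smaller polydiscs and translating the coordinates slightly, one chart at a time, we may assume that the tori $P_i$ are pairwise transverse. Then $Z_i = P_i \cap \bigcup_{j \neq i} P_j$ is finite. The tori are thin because $n \geq 3$.

\begin{lemma}
\label{lem_tori}
There are pairwise disjoint compact sets $B_i \subset P_i$, with union $B$, having the following property. For each $x \in \frac12\Pi_i \setminus B$ there is a continuous family of analytic discs in $\Pi_i$ whose centres fill a neighbourhood of $x$, whose boundaries lie in $B_i$, which avoid $B_j$ for all $j \neq i$, and whose components are Blaschke products of degree two.
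\end{lemma}
\begin{proof}
Write $m_\alpha(\tau) = (\tau+\alpha)/(1+\bar\alpha\tau)$. For $a, \alpha \in \Delta^n$ and $\theta \in \RR^n$ consider the disc with components
\[
	f_k(\tau) = m_{a_k}\big(e^{i\theta_k}\,\tau\, m_{\alpha_k}(\tau)\big)\,, \qquad k = 1,\dots,n\,.
\]
It has centre $a$ and boundary in $P_i$. For $|\tau| = 1$, the map $\theta \mapsto f(\tau)$ is a submersion onto $P_i$. For $0 < |\tau| < 1$, the map $\alpha \mapsto f(\tau)$ is a local diffeomorphism, since the ratio of $|\partial_{\bar\alpha} m_\alpha(\tau)|$ to $|\partial_\alpha m_\alpha(\tau)|$ is $|\tau\, m_\alpha(\tau)| < 1$. Hence for each $a$ and almost all $(\alpha,\theta)$, the boundary of $f$ avoids $Z_i$ and $f(\Delta \setminus \{0\})$ avoids all the tori.

By compactness of $\frac12\Pi_i$ there is a compact set $B_i \subset P_i \setminus Z_i$ such that, for every $a \in \frac12\Pi_i$, the boundary of $f$ lies in the relative interior of $B_i$ for a non-empty open set of parameters $(\alpha,\theta)$. These sets $B_i$ are disjoint. For $a = x$, a generic parameter in that open set gives a disc avoiding $B_j$ for all $j \neq i$. We now let $a$ vary near $x$.
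\end{proof}

We introduce coordinates near $P_i$, omitting the index $i$ for the moment. Write $z_k = e^{i\zeta_k}$ and $\zeta_k = x_k + iy_k$, so that $y_k = -\log|z_k|$. On the covering space $\CC^n$ of $(\CC^*)^n$ we use the holomorphic coordinates $t$ and $w = (w_2,\dots,w_n)$, where
\[
	t = \zeta_1\,, \qquad w_2 = \zeta_1 + i\zeta_2\,, \qquad w_k = \zeta_k \quad (k \geq 3)\,.
\]
We also put
\begin{gather*}
	\mu = t - \Re w_2 = y_2 + iy_1\,, \qquad \eta = (y_3,\dots,y_n)\,, \\
	\xi_1 = \Re w_2 + |\eta|^2\,, \qquad \xi_2 = \Im w_2 + |\eta|^2\,, \\
	\xi_k = \Re(w_2+w_k) + |\eta|^2 \quad (k \geq 3)\,.
\end{gather*}
Then $(\xi,\eta)$ are global real coordinates on the $w$-space $\CC^{n-1}$. The functions $(\mu,\xi,\eta)$ identify $(\CC^*)^n$ with $\CC \times (\RR/2\pi\ZZ)^n \times \RR^{n-2}$, and the torus with $\{\mu = 0,\ \eta = 0\}$. The sets on which $\xi$ and $\eta$ are constant are complex curves with coordinate $\mu$. The term $|\eta|^2$ is included so that the level sets of each $\xi_k$ are not Levi-flat.

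Choose a neighbourhood $W_i$ of $B_i$ in $P_i$ and a number $\rho_i \in (0,1)$ so that the sets
\[
	N_i^+ = \{|\mu| \leq 2\rho_i,\ \xi \in \overline W_i,\ |\eta| \leq \rho_i\}
\]
lie in their respective charts and are pairwise disjoint. Let $N_i = \{|\mu| < \rho_i,\ \xi \in W_i,\ |\eta| < \rho_i\}$.

The cuts near $B_i$ depend on two small positive numbers $r = r_i < \rho_i/2$ and $\delta = \delta_i$. Divide the $\xi$-torus by a cubical grid of side less than $r/2$, and keep those closed cubes $Q$ that meet $B_i$. Their union contains $B_i$ in its interior, and we take $r$ so small that it lies in $W_i$. Lift each $Q$ to $\RR^n$. Let $Q_\delta$ be the open cube of points of $Q$ at distance more than $\delta$ from $\partial Q$, and let $t_Q$ be the first coordinate of the centre of $Q$. Define
\begin{gather*}
	c_Q = \{w : \xi \in Q_\delta,\ |\eta| < r^2\}\,, \\
	V_Q = \{|t-t_Q| < r\} \times c_Q\,, \qquad D_Q = \{|t-t_Q| = r\} \times \overline c_Q\,.
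\end{gather*}
For $w \in \overline c_Q$ we have $|\Re w_2 - t_Q| \leq r/4 + r^4$, and hence
\begin{equation}
\label{eq_comparison}
	\big|\,|\mu| - |t-t_Q|\,\big| < r/2\,.
\end{equation}
We regard $V_Q$ and $D_Q$ as subsets of $N_i \subset X$. The closures $\overline V_Q$ are pairwise disjoint, and they lie in any given neighbourhood of $B_i$ once $r$ is small. Moreover,
\begin{equation}
\label{eq_cuts}
	D_Q \subset \{|\mu| > r/2,\ |\eta| \leq r^2\}\,.
\end{equation}

From now on $Q$ ranges over the chosen cubes of all the tori. The set $D = \bigcup_Q D_Q$ is closed in $X$. For each $Q$ take a separate copy of the domain
\[
	T_Q = \{(t,w) \in \CC^n : w \in c_Q \ \text{ or } \ |t-t_Q| > r\}\,,
\]
and glue it to $X \setminus D$ by the identity map of $V_Q$. Call the result $Y_0$.

This space is Hausdorff. Indeed, suppose that a sequence in $V_Q$ converges both in $T_Q$ and in $X \setminus D$. Its limit $(t,w)$ has $|t-t_Q| \leq r$. Membership of $T_Q$ forces $w \in c_Q$, and avoidance of $D_Q$ then forces $|t-t_Q| < r$, so the limit is in $V_Q$. Thus $Y_0$ is a complex manifold. Its open subset $O = \bigcup_Q T_Q$ is a disjoint union, and is Oka by Lemma \ref{lem_model}. Let $\widehat O$ be the disc closure of $O$ in $Y_0$.

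\begin{lemma}
\label{lem_gaps}
Given $r_i$ and the grid, we can choose $\delta_i$ so that $B_i \subset \widehat O$, whatever choices are made for the other tori.
\end{lemma}
\begin{proof}
Let $M \subset N_i$ be the set where $|\mu| < r/2$, $|\eta| < r^2$, and $\xi$ is interior to the union of the chosen cubes. This is a neighbourhood of $B_i$ that does not depend on $\delta$, and by \eqref{eq_cuts} it does not meet $D$. Let $M_0$ consist of the points of $M$ having a neighbourhood that lies in $\widehat O$ for all sufficiently small $\delta$, regardless of the other choices. If an analytic disc in $M$ has its boundary in $M_0$, then its centre is in $M_0$. This follows from compactness of the boundary, on considering also the nearby discs. It suffices to show that $M_0 = M$.

By \eqref{eq_comparison}, $M_0$ contains the points of $M$ for which $\xi$ is interior to a cube.

Next let $p \in M$ be such that $\xi(p)$ is in the relative interior of a facet, on which $\xi_k$ is constant. Starting at $p$, add $\tau$ to $w_3$. This changes $|\eta|^2$ by
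\[
	2y_3(p)\Im\tau - \tfrac12\Re\tau^2 + \tfrac12|\tau|^2\,.
\]
Hence it changes $\xi_k$ by $\Re q(\tau) + \frac12|\tau|^2$, where $q$ is a polynomial with $q(0) = 0$. At the same time add $-q(\tau)$ to $w_2$ if $k \neq 2$, or $-iq(\tau)$ if $k = 2$. We obtain a holomorphic curve through $p$ on which
\[
	\xi_k = \xi_k(p) + \tfrac12|\tau|^2\,.
\]
A small disc $|\tau| \leq \varepsilon$ on this curve lies in $M$, and on its boundary $\xi$ is interior to a cube. Thus $p \in M_0$.

The remaining points of $M$ lie in finitely many submanifolds of real codimension two. Each of them is the centre of a small affine disc whose boundary avoids these submanifolds, by transversality. So they too belong to $M_0$.
\end{proof}

We always choose $\delta_i$ in this way, so that only the numbers $r_i$ remain to be fixed.

\begin{lemma}
\label{lem_everything}
The numbers $r_i$ can be chosen so that $\widehat O = Y_0$.
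\end{lemma}
\begin{proof}
We claim that to each $x \in X \setminus B$ we can assign a neighbourhood $U_x$, a compact set $C_x \subset X$ and a number $\varepsilon_x > 0$ with the following property. If $r_j < \varepsilon_x$ for all $j$ such that $N_j$ meets $C_x$, then $U_x$ avoids $D$ and lies in $\widehat O$.

Suppose first that $x \in L$, say $x \in \frac12\Pi_i$. Take the discs of Lemma \ref{lem_tori}, with centres in a compact neighbourhood of $x$, and put $C_x = \Pi_i$. For $j \neq i$ these discs avoid the cuts in $N_j$ when $r_j$ is small. To deal with the cuts in $N_i$, recall that a non-constant finite Blaschke product has no critical point on the unit circle. So along our discs, for $|\tau|$ near $1$, each $y_k$ is bounded above and below by positive multiples of $1-|\tau|$. In particular $|\eta| \geq \kappa|\mu|$ there, for some constant $\kappa > 0$. By \eqref{eq_cuts}, this part of the discs avoids the cuts when $2r_i < \kappa$. The remaining part stays away from $P_i$, so it also avoids them when $r_i$ is small. The discs are then discs in $Y_0$, and their boundaries lie in $\widehat O$ by Lemma \ref{lem_gaps}. This proves the claim for $x \in L$.

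For $x \notin L$ take the disc given by (a). Since $B$ is thin, we can perturb the disc, keeping its centre, so that it avoids $B$. Include it in a small compact family of discs avoiding $B$, with centres filling a neighbourhood of $x$ and boundaries in $L$. The boundaries form a compact subset of $L \setminus B$, which is covered by the sets $U_{x'}$ for finitely many of its points $x'$. Let $C_x$ be the union of the discs and these sets $C_{x'}$. The claim then holds for small $\varepsilon_x$.

We keep all these perturbations within distance one of the original discs, in some complete metric on $X$. By admissibility and local finiteness of the $\Pi_i$, the points $x$ for which $C_x$ meets a given compact set then form a relatively compact set. Cover the closed set $X \setminus \bigcup_i N_i$ by sets $U_x$, with $x$ running through a closed discrete subset. Each $r_j$ is subject to only finitely many of the resulting conditions, so we can arrange that
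\begin{equation}
\label{eq_outside}
	X \setminus \textstyle\bigcup_i N_i \subset \widehat O\,.
\end{equation}

It remains to consider a point $(t_0,w_0)$ of $N_i \setminus D$. If $w_0$ lies in none of the sets $\overline c_Q$ (modulo periods), then the point is on the analytic disc $\{w = w_0,\ |\mu| \leq \rho_i\}$. This disc avoids $D$, and its boundary lies in $\widehat O$ by \eqref{eq_outside}. Hence the point is in $\widehat O$.

Finally, suppose that $w_0 \in \overline c_Q$, so that $|t_0 - t_Q| \neq r_i$. Let $c^+$ be a small neighbourhood of $\overline c_Q$ that meets no other $\overline c_{Q'}$. By \eqref{eq_comparison}, the slice $\{t_0\} \times c^+$ lies in $N_i^+ \setminus D$. By what we have shown, the set $\{w \in c^+ : (t_0,w) \notin \widehat O\}$ is a closed subset of $\overline c_Q$, and so is compact. If it were non-empty, it would contain a point of greatest Euclidean norm. As $n-1 \geq 2$, that point is the centre of a small affine disc in $c^+$ whose boundary points have strictly greater norm. The boundary of the corresponding disc in the slice lies in $\widehat O$, and hence so does its centre, a contradiction.
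\end{proof}

To compare the result with $X$ we use an elementary fact. It expresses the idea, familiar from the h-principle on open manifolds, that unwanted sets can be sent to infinity. Say that a closed subset $A$ of a smooth manifold $M$ can be \emph{pushed to infinity} if, for every neighbourhood $U$ of $A$ and every compact $C \subset M$, there is an ambient isotopy with compact support in $U$ whose final map takes $A$ off $C$.

\begin{lemma}
\label{lem_pushing}
If $A$ can be pushed to infinity, then the inclusion $M \setminus A \to M$ is smoothly isotopic, through open embeddings, to a diffeomorphism. The isotopy can be taken stationary outside any given neighbourhood of $A$.
\end{lemma}
\begin{proof}
Exhaust $M \setminus A$ by compact sets $K_j$ and $M$ by compact sets $C_j$, with $C_0 = \varnothing$. Starting with $g_0 = \mathrm{id}$, we define diffeomorphisms $g_j$ of $M$ such that $g_j(A) \cap C_j = \varnothing$. Given $g_j$, choose an isotopy supported in the given neighbourhood and away from $K_j \cup g_j^{-1}(C_j)$, whose final map $h_j$ takes $A$ off $g_j^{-1}(C_{j+1})$. Put $g_{j+1} = g_j \circ h_j$. The maps $g_j$ are eventually constant on each compact subset of $M \setminus A$, and their inverses are eventually constant on each compact subset of $M$. So they converge to a diffeomorphism $M \setminus A \to M$. Concatenating the isotopies gives the result.
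\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Fix the $r_i$ as in Lemma \ref{lem_everything}. For each $Q$, let $w_Q \in \partial c_Q$ be the point at which $\xi$ is the centre of $Q$ and $\eta = (r^2,0,\dots,0)$. The disc
\[
	\Delta_Q = \{|t-t_Q| \leq r\} \times \{w_Q\}
\]
has its boundary in $D_Q$ and is disjoint from $V_Q$.

We join the centre of $\Delta_Q$ to infinity by a properly embedded smooth ray $R_Q \subset X \setminus K$. It begins with a short segment on which $t$ and $\xi$ are constant and $\eta$ moves radially outwards, and it continues along a path given by (b). These paths form a locally finite family. The sets $\overline V_Q$, with their initial segments, are disjoint and locally finite, and each has small neighbourhoods in which its complement is connected. We can therefore divert the paths around them. By general position we may thus assume that the rays are pairwise disjoint, form a locally finite family, and meet $\bigcup_Q \overline V_Q$ only in their initial points. Put
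\[
	A_Q = D_Q \cup \Delta_Q \cup R_Q\,, \qquad A = \textstyle\bigcup_Q A_Q\,, \qquad X_0 = X \setminus A\,.
\]

The set $E = A \setminus D$ is a closed subset of $Y_0$, disjoint from $O$. It consists of pieces of real dimension at most two, so it is thin. By Lemma \ref{lem_everything} and Proposition \ref{prop_closure}, the manifold
\[
	Y = Y_0 \setminus E = X_0 \cup \textstyle\bigcup_Q T_Q
\]
is Oka.

The closed set $Y \setminus X_0$ is the locally finite disjoint union of the sets $T_Q \setminus V_Q$. By Lemma \ref{lem_model}, each of these is the product of its boundary with $[0,\infty)$. Flowing along the second factor, with a cut-off of large compact support, shows that $Y \setminus X_0$ can be pushed to infinity in $Y$.

We check that $A$ can be pushed to infinity in $X$. Given $U$ and $C$, only finitely many $A_Q$ meet $C$, and we may treat them in disjoint neighbourhoods that miss the others. We use three flows, each cut off inside $U$.
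\begin{enumerate}[(i)]
\item Near $D_Q$, contract $w$ towards $w_Q$ linearly in the coordinates $(\xi,\eta)$, keeping $t$ fixed. This fixes $\Delta_Q \cup R_Q$ and moves $D_Q$, within itself, into any prescribed neighbourhood of $\Delta_Q$.
\item Near $\Delta_Q$, contract $t$ towards $t_Q$, keeping $w$ fixed. This fixes $R_Q$ and moves a small neighbourhood of $\Delta_Q$ into any prescribed neighbourhood of the initial point of $R_Q$.
\item Flow along $R_Q$ until the ray has left $C$. This also takes a neighbourhood of its initial point off $C$.
\end{enumerate}
Choosing these isotopies in reverse order and applying them in the order listed, we move $A_Q$ off $C$.

Let $U$ be a neighbourhood of $A$ whose closure misses $K$. By Lemma \ref{lem_pushing} there are smooth isotopies of open embeddings $\alpha_s : X_0 \to X$ and $\beta_s : X_0 \to Y$, stationary outside $U$, such that $\alpha_0, \beta_0$ are the inclusions and $\alpha_1, \beta_1$ are diffeomorphisms. Both inclusions are holomorphic. Writing $J_Y$ for the complex structure of $Y$, the paths $\alpha_{1-s}^*J$ and $\beta_s^*J_Y$ therefore fit together into a path of complex structures on $X_0$ from $\alpha_1^*J$ to the Oka structure $\beta_1^*J_Y$. We reparametrise it smoothly and transport it to $X$ by $\alpha_1$. The resulting structures agree with $J$ outside $U$.
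\end{proof}

Since $A$ has measure zero, the set $U$ on which the complex structure is changed can be given arbitrarily small volume in any Riemannian metric.

\section{New examples of Oka manifolds}
\label{sec_newexamples}

\noindent
Theorem \ref{thm_main} reduces the existence of Oka structures on non-compact manifolds to the existence of complex structures. On the latter question we recall a theorem of Landweber \cite{Landweber:1974}: on an open $2n$-manifold with the homotopy type of a complex of dimension at most $n$, every almost complex structure is homotopic to an integrable one.

\begin{corollary}
Let $n \geq 3$. A connected non-compact smooth $2n$-manifold admits an Oka structure if and only if it admits a complex structure. In particular, the following manifolds admit Oka structures.
\begin{enumerate}[\rm(i)]
\item Every domain in $\RR^{2n}$.
\item The complement of a point in any connected compact complex manifold of dimension $n$.
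\item Every connected open almost complex $2n$-manifold with the homotopy type of a complex of dimension at most $n$.
\end{enumerate}
\end{corollary}

For example, a compact quotient of the ball in $\CC^3$, with one point removed, is diffeomorphic to an Oka manifold. We next turn to homotopy types.

\begin{corollary}
\label{cor_dimension}
Let $d \geq 3$. Every connected countable CW complex of dimension at most $d$ is homotopy equivalent to an Oka manifold of dimension $d$. There is a finite complex of dimension $d$ that is not homotopy equivalent to any complex manifold of smaller dimension.
\end{corollary}
\begin{proof}
Such a complex is homotopy equivalent to a Stein manifold of dimension $d$. This is a consequence of \cite{Eliashberg:1990}; see \cite[Sec.\ 2]{Guo:2026}. We apply Theorem \ref{thm_main} to that manifold.

For the second statement, take the product of $d$ figure eights. It is aspherical, and its fundamental group is the product of $d$ free groups of rank two. By Bestvina, Kapovich and Kleiner \cite{Bestvina:2002}, this group does not act properly discontinuously on any contractible manifold of real dimension less than $2d$.
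\end{proof}

In particular, every countable group is the fundamental group of an Oka threefold. The problem of the least dimension is posed in \cite{Guo:2026} for Oka open subsets of Euclidean space. Corollary \ref{cor_dimension} solves its analogue for Oka manifolds when $d \geq 3$, but we do not claim that our manifolds embed as open subsets of $\CC^d$.

The relative form of the theorem shows that a compact piece of a Stein manifold can be kept intact.

\begin{corollary}
Let $K$ be a holomorphically convex compact set in a connected Stein manifold $X$ of dimension at least three. Then $X$ carries an Oka structure that agrees with the given structure near $K$. In particular, every compact strongly pseudoconvex Stein domain of dimension at least three is a deformation retract of an Oka manifold of the same dimension.
\end{corollary}
\begin{proof}
We show that $K$ is admissible. By Globevnik \cite{Globevnik:2000}, every point of a Stein manifold of dimension at least two is the centre of a proper holomorphic map from $\Delta$. Restricting these maps to smaller discs, perturbing them, and using compactness, we find an open neighbourhood $V$ of $K$ whose points are centres of analytic discs with boundaries in a fixed compact subset of $X \setminus K$. Let $L$ be a closed set disjoint from $K$ whose interior contains this compact set and $X \setminus V$. Outside $V$ we use constant discs. By the maximum principle, $X \setminus K$ has no relatively compact component, so the paths can be chosen as for the empty set. For the last statement, take $X$ to be a slightly larger sublevel set of a strictly plurisubharmonic defining function.
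\end{proof}

\section{Acyclic embeddings of complex manifolds}
\label{sec_acyclicembeddings}

\noindent
We now return to acyclic embeddings. A connected manifold that is not itself Oka cannot embed properly into an Oka manifold of the same dimension, so the following result has the least possible codimension. Unlike the results of \cite{Ritter:2013} and \cite{Guo:2026}, it does not require the source to be Stein.

\begin{theorem}
\label{thm_hypersurface}
Every connected complex manifold $S$ has an acyclic proper holomorphic embedding into an Oka manifold of dimension $\dim S + 1$.
\end{theorem}

\begin{proof}
The case of a point is trivial. Suppose that $\dim S \geq 2$. The set $K = S \times \overline\Delta$ is admissible in $S \times \CC$. Indeed, take $L = S \times \{|z| \geq 2\}$. To a point $(p,z)$ assign the constant disc if $|z| > 2$, and the disc $\tau \mapsto (p, z+5\tau)$ otherwise. For the paths, move $z$ radially outwards. By Theorem \ref{thm_main}, $S \times \CC$ has an Oka structure equal to the product structure near $K$. The inclusion of $S \times \{0\}$ is the required embedding.

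Now let $S$ be a Riemann surface. We construct the target by gluing contractible pieces with a prescribed nerve, a method used in higher dimensions in \cite{Guo:2026}. Take a fine smooth triangulation of $S$ and slightly enlarge the handles of the associated handle decomposition. This gives a locally finite cover of $S$ by smoothly bounded discs $U_\sigma$, indexed by the vertices $v$, edges $e$ and faces $f$, with the following properties. Two of the discs meet when one simplex contains the other, and otherwise they have disjoint closures. All non-empty intersections are discs. The boundary curves meet transversely and without triple points. Finally, $\overline U_\sigma$ and the closures of all the discs meeting it lie in a coordinate disc, with coordinate $\psi_\sigma$ satisfying $|\psi_\sigma| < 1/2$.

For each face $f$ and a small $\varepsilon_f > 0$, let
\[
	\Omega_f = \{(a,b) \in S \times S : a \in U_f,\ |\psi_f(b) - \psi_f(a)| < \varepsilon_f\}\,.
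\]
With $\lambda = \psi_f(b) - \psi_f(a)$, this is the product $U_f \times \{|\lambda| < \varepsilon_f\}$. Let $\Omega \subset S \times S$ be the union of the sets $\Omega_f$ and the sets $U_v \times U_e$ with $v \in e$. Put
\[
	V_v = \{(a,b) \in \Omega : a \in U_v\}\,, \qquad V_e = \{(a,b) \in \Omega : b \in U_e\}\,.
\]
If the $\varepsilon_f$ are small, the only non-empty intersections among these sets are $V_v \cap V_e = U_v \times U_e$ for $v \in e$. For a vertex or edge $\sigma$, let $T_\sigma = T(\psi_\sigma(U_\sigma)) \subset \CC^2$. By Lemma \ref{lem_model} this domain is Oka and contractible. Form $Y$ by gluing the $T_\sigma$ to $\Omega$ along the open embeddings
\begin{align*}
	V_v \to T_v\,, &\qquad (a,b) \mapsto (\psi_v(b),\psi_v(a))\,, \\
	V_e \to T_e\,, &\qquad (a,b) \mapsto (\psi_e(a),\psi_e(b))\,.
\end{align*}

Since $|\psi_\sigma| < 1/2$, if a sequence $(a_j,b_j)$ in $V_v$ converges in $T_v$, then $a_j$ converges in $U_v$. Likewise, convergence in $T_e$ of a sequence in $V_e$ forces $b_j$ to converge in $U_e$. So a sequence that converges in two of the pieces $\Omega$, $T_v$, $T_e$ converges in their overlap. Thus $Y$ is Hausdorff, and is a complex surface covered by the sets $T_\sigma$ and $\Omega_f$.

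The union $O$ of the $T_\sigma$ is Oka, because the families of entire curves in the proof of Lemma \ref{lem_model} verify the hypothesis of Theorem \ref{thm_criterion} at each of its points. For each face, choose a closed analytic disc $U_f' \subset U_f$ so large that the closure of $U_f \setminus U_f'$ is covered by the sets $U_v$ and $U_e$. If $\varepsilon_f$ is small, then $O$ contains every point $(a,\lambda) \in \Omega_f$ with $a$ outside the interior of $U_f'$. The other points of $\Omega_f$ lie on the discs $U_f' \times \{\lambda\}$, whose boundaries are in $O$. Hence $Y$ is Oka by Lemma \ref{lem_propagation}.

We map $S$ to $Y$ diagonally, sending $a \in U_f$ to $(a,a) \in \Omega_f$ and $a \in U_\sigma$ to $(\psi_\sigma(a),\psi_\sigma(a)) \in T_\sigma$. These definitions agree on overlaps. The preimages of $\Omega_f$ and $T_\sigma$ are $U_f$ and $U_\sigma$, and each is embedded as a closed submanifold. So we have a proper holomorphic embedding.

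Finally, the two covers have the same nerve, and all their non-empty intersections are contractible. In $Y$ this is clear for $T_v \cap T_e = U_v \times U_e$. An intersection involving $\Omega_f$ is cut out of $U_f \times \{|\lambda| < \varepsilon_f\}$ by one or both of the conditions $a \in U_v$ and $\psi_f(a) + \lambda \in \psi_f(U_e)$. As the boundary curves are transverse, for small $\varepsilon_f$ this is a trivial bundle over the $\lambda$-disc, whose fibre is the corresponding intersection in $S$. The embedding is therefore a homotopy equivalence \cite[Sec.\ 4.G]{Hatcher:2002}.
\end{proof}

Our methods give the Oka property only. They do not show that the targets in Theorem \ref{thm_hypersurface} can be taken elliptic or Stein, as is asked in \cite{Ritter:2013} for Stein sources. They also leave one dimension open in Theorem \ref{thm_main}. The statement is false for $n = 1$, since $\CC$ and $\CC^*$ are the only non-compact Oka curves. For $n = 2$ neither the tori $P_i$ nor the discs $\Delta_Q$ are thin, and we do not know whether every non-compact complex surface is diffeomorphic to an Oka surface.

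\end{document}
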